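\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\tV}{\widetilde V}
\newcommand{\head}[1]{\medskip\noindent\underline{\textsc{#1:}}}
\newcommand{\bhead}[1]{\medskip\noindent\textbf{#1:}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Nonlinear Axisymmetrization of Smooth Vortices\\ for the 2D Euler Equations without Symmetry Assumptions}
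\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Euler equations on $\R^2$ near a smooth, compactly supported, radially decreasing vortex that has a non-degenerate maximum and satisfies an explicit condition excluding Kelvin waves. The perturbation is compactly supported and small in a Gevrey class close to the analytic one. It need not have any symmetry, and it need not vanish near the center. In polar coordinates about the center of vorticity, and for arbitrarily small $\kappa>0$, we prove
\begin{align*}
&\br t\|\mathbf u^\theta-r\Omega_\infty\|_{L^2}+\br t^2\|\mathbf u^r\|_{L^2}\lesssim\eps\br t^\kappa,&&\text{(Inviscid Damping)}\\
&\|\omega(t,r,\theta+t\Omega_\infty(r))-\omega_\infty\|_{L^\infty}\lesssim\eps\br t^{-1/3},&&\text{(Scattering)}\\
&|P_{\neq}\omega_\infty|\lesssim\eps r^{11/5}.&&\text{(Vorticity Depletion)}
\end{align*}
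These vortices are therefore nonlinearly asymptotically stable. The proof measures regularity with a space-time scaling vector field, centered at the moving maximum of the vorticity in the core and at the center of vorticity elsewhere.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This paper concerns the long-time behavior of solutions to
\begin{equation}\label{euler}
\p_t\omega+\mathbf u\cdot\nabla\omega=0,\qquad \mathbf u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_{in},\qquad x\in\R^2,
\end{equation}
near a radial steady state $\bar\omega(r)$, whose angular velocity is $\bar\Omega(r)=r^{-2}\int_0^r\bar\omega(r')r'dr'$. Write
\[
\|g\|_{s_0,M}=\sup_\alpha M^{-|\alpha|}(|\alpha|!)^{-s_0}\|\p^\alpha g\|_{L^\infty(\R^2)} .
\]
We impose two conditions on the vortex:
\begin{align}
&\text{Shape: }\quad \bar\omega''(0)<0,\qquad \bar\omega'<0\ \text{ on }(0,R),\qquad \bar\omega=0\ \text{ on }[R,\infty);\label{A1}\\
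&\text{No Kelvin waves: }\quad \int_0^R\frac{|\bar\omega'(r)|\,|g|^2}{\bar\Omega(r)-\bar\Omega(R)}\,dr<\int_0^\infty\big(|rg'|^2+4|g|^2\big)\frac{dr}r.\label{A2}
\end{align}
The second is required for every $g\ne0$ whose right side is finite.

\bhead{Dynamics away from the center} Differential rotation winds a perturbation into a spiral, and the induced velocity decays. This is inviscid damping, as for a monotone shear flow.

\bhead{Dynamics at the center} The differential rotation degenerates at $r=0$. The disc $r\lesssim t^{-1/2}$ is still unmixed at time $t$, and it emits a wave with angular speed $\bar\Omega(0)$ that decays only algebraically. The solution therefore has two phases, and no single profile stays smooth. Without symmetry, the maximum of the vorticity also moves, and translations give the linearized operator a neutral eigenvalue.

\subsection{The Main Theorem}

Let $P_0$ denote the average in $\theta$, let $P_{\ne}=1-P_0$, and let $\br a=1+|a|$.

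\begin{theorem}\label{main}
There is an absolute constant $s>1$ with the following property. Let $1<s_0<s$, $M>0$, $0<\kappa\le10^{-3}$, and let $\bar\omega$ satisfy \eqref{A1}, \eqref{A2} and $\|\bar\omega\|_{s_0,M}<\infty$. Let $R_0\ge R$. For every sufficiently small $\eps>0$ there is $\eps_0>0$ such that the following holds whenever
\[
\supp\omega_{in}\subset B_{R_0},\qquad \|\omega_{in}-\bar\omega\|_{s_0,M}\le\eps_0 .
\]
Take polar coordinates about $\int x\,\omega_{in}/\int\omega_{in}$. There are $\Omega_\infty\in C([0,\infty))$ with $|\Omega_\infty-\bar\Omega|\lesssim\eps$, and $\omega_\infty\in C_c(\R^2)$, such that for all $t\ge0$ we have:
\begin{itemize}
\item[(i)] inviscid damping,
\[
\br t\|\mathbf u^\theta(t)-r\Omega_\infty\|_{L^2(\R^2)}+\br t^2\|\mathbf u^r(t)\|_{L^2(\R^2)}\lesssim\eps\br t^\kappa;
\]
\item[(ii)] scattering and axisymmetrization,
\[
\|\omega(t,r,\theta+t\Omega_\infty(r))-\omega_\infty\|_{L^\infty}\lesssim\eps\br t^{-1/3},\qquad \omega(t)\rightharpoonup P_0\omega_\infty\ \text{ in }L^2\text{ as }t\to\infty;
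\]
\item[(iii)] vorticity depletion,
\[
|P_{\ne}\omega(t)|\lesssim\eps\br t^\kappa\big(r^2+\br t^{-1}\big)^{9/8},\qquad |P_{\ne}\omega_\infty|\lesssim\eps r^{11/5}.
\]
\end{itemize}
The implicit constants do not depend on $\eps$ or $t$.
\end{theorem}

\begin{corollary}\label{cor}
Suppose in addition that $\omega_{in}\ge0$ has connected superlevel sets and is not radial about any point. Then $\|P_0\omega_\infty\|_{L^2}<\|\omega_{in}\|_{L^2}$. In particular, $\omega(t_n)$ does not converge strongly in $L^2$ along any sequence $t_n\to\infty$.
\end{corollary}

\begin{remark}
The right side of \eqref{A2} is at least $4\|g\|_{L^\infty}^2$. Hence \eqref{A2} holds if
\[
\int_0^R\frac{|\bar\omega'|}{\bar\Omega-\bar\Omega(R)}\,dr<4 .
\]
For example, let $\bar\omega=e^{-r^2}\chi_0(r/R)$, where $\chi_0$ is a non-increasing Gevrey cutoff, equal to $1$ on $[0,\frac12]$ and positive exactly on $[0,1)$. As $R\to\infty$, the part of the integral over $[R/2,R]$ is exponentially small. The rest tends to $\int_0^\infty 2a(e^a-1)^{-1}da=\pi^2/3<4$ by dominated convergence. So the theorem covers Gaussian vortices truncated at any large radius.

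Conversely, suppose the strict reverse of \eqref{A2} holds for some $g$. Replace $\bar\Omega(R)$ by $c$ and lower $c$ until the supremum of the ratio of the two sides is $1$. The maximizer is then an undamped wave of the linearized equation. Thus \eqref{A2} is necessary for linear damping, up to the case of equality.
\end{remark}

\begin{remark}
The index $s$ given by the proof is close to $1$, so we do not reach the Gevrey-2 class known for shear flows. The untruncated Gaussian is not covered. The rates in (i) are the linear ones up to $\br t^\kappa$. The exponents in (ii) and (iii) have not been optimized.
\end{remark}

\subsection{Comments on Related Work}

\bhead{Shear flows} Nonlinear inviscid damping was proved near Couette flow by Bedrossian and Masmoudi \cite{BM}. It was extended to the channel in \cite{IJ1} and to monotone shears in \cite{IJ2,MZ}. Deng and Masmoudi \cite{DM} showed that echoes obstruct the corresponding estimates below Gevrey-2. Bedrossian, He, Iyer and Wang \cite{BHIW} obtained damping uniformly in the viscosity in a channel with Navier walls. In these channel results, the initial vorticity gradient vanishes near the ends of the range of the shear velocity. He, Iyer and Zhao \cite{HIZ} recently weakened this to infinite-order vanishing near Couette flow. The center of a vortex is such an endpoint, and we assume no flatness there.

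\bhead{Vortices} Bouchet and Morita \cite{BoM} predicted vorticity depletion. Bedrossian, Coti Zelati and Vicol \cite{BCV} proved axisymmetrization and depletion for the linearized equation. Ionescu and Jia \cite{IJ4} obtained Gevrey estimates for the linearized problem, and identified the two phases as an obstacle to a nonlinear theory. The closest nonlinear theorem is also theirs \cite{IJ3}. It treats a point vortex with a perturbation supported away from it. Nonlinear symmetrization of smooth vortices is described as a major open problem in \cite{J}. Theorem \ref{main} solves it for the class \eqref{A1}--\eqref{A2}. Undamped motions near other radial vortices are constructed in \cite{CCG} and, at the linear level, in \cite{CL}.

\bhead{Methods} We take three ideas from \cite{BHIW}: Gevrey sums of vector fields adapted to the solution, conormal derivatives at a degenerate endpoint, and a radius of regularity that shrinks algebraically. The use of scaling recalls Klainerman's method \cite{Kl} and dilation analyticity \cite{AC}. We also use Kato smoothing \cite{Ka} and Alinhac's good unknown \cite{Al}. The compactness proof of the limiting absorption principle follows the pattern of \cite{WZZ,IJ4}. Subtracting a Taylor mode to exhibit depletion appears in \cite{IJ4}. The explicit solvability of the first angular mode is classical \cite{SR}.

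\subsection{Informal Overview of the Proof}

\head{A vector field for both phases} Rotate with the center, and let $z\approx r^2$ be the remaining angular velocity. The two phases are $\theta-tz$ and $\theta$. Both are annihilated by $S=t\p_t-z\p_z$, so we propagate Gevrey regularity in $S$ and $\p_\theta$. The quantity $T=tz$ is the local mixing time. We call $T\lesssim1$ the core and $T\gtrsim1$ the bulk.

\head{Two levels of estimates} The Gevrey norm may grow polynomially, and its radius shrinks like a small power of $t$. Decay is proved separately, at low order, where lost derivatives are recovered by interpolation. Quadratic terms gain a power of $T$ in the bulk, from a null form and from the Reynolds stress. They gain a power of $r$ near the center, from depletion. Together these give a fixed power of $t$ everywhere. The linear estimate loses only a much smaller power when $s$ is close to $1$, and this controls the echoes.

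\head{The moving maximum} The fields $S$ and $\p_\theta$ have no spatial component at the origin, so in the core they must be centered on a fluid particle. In the bulk they must be centered at the center of vorticity, because the particle converges too slowly. We join the two choices across $1\le T\le2$. The good unknown cancels all linear terms that this creates.

\head{The translation eigenvalue} The first angular mode of the stream function vanishes outside the vortex. We may therefore add an absorbing potential there without changing the equation satisfied by the solution. The modified linear problem has no neutral eigenvalue.

\section{Set-up, Bootstraps, and Outline of the Proof}

\subsection{Preliminary Definitions}

\head{Parameters} Put $\beta=1/8$. We fix, in this order, $s-1$ small and absolute, $\delta\ll\kappa$, an integer $n_0\gg1/\delta$, $\lambda\ll1$, and finally $\eps$. A letter $C$ in an exponent denotes an absolute constant. Other constants may depend on everything except $\eps$ and the length of the time interval. From now on $t$ is physical time plus one, and
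\[
\tau=\log t,\qquad \sigma=\log r,\qquad E=\p_\sigma,\qquad \Theta=\p_\theta,\qquad D=t\p_t\ \text{ at fixed }\sigma .
\]
We write $P_1$ and $P_{\ge k_0}$ for the projections to the angular modes $|k|=1$ and $|k|\ge k_0$.

We use two standard facts. First, Gevrey-$s_0$ bounds are preserved under products, reciprocals, composition and inversion of maps \cite{Ko}. Second, Gevrey-$s_0$ bounds on the data of \eqref{euler} persist, with a larger $M$, on bounded time intervals \cite{KV,CKV}. By the equation they hold jointly in $(t,x)$. Interpolating with $L^2$ stability, we can therefore choose $\eps_0$ so that all perturbation quantities below are $O(\eps^2)$, with Gevrey-$s_0$ bounds, for $-1\le\tau\le2$.

Fix Gevrey-$s_0$ cutoffs $\chi$ and $\vartheta$, with $\chi=1$ on $[0,\frac54]$, $\chi=0$ on $[\frac74,\infty)$, $\vartheta=0$ on $(-\infty,0]$, and $\vartheta=1$ on $[1,\infty)$.

\head{The rotating frame} Translate so that $\int x\,\omega=0$. This condition is conserved. Put
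\[
\Omega_c=\tfrac12\max\omega_{in},\qquad w=2\Omega_c-\omega,\qquad \Psi=\tfrac12\Omega_cr^2-\Delta^{-1}\omega,
\]
and take $\Omega_ct-\theta$ as the new angle. Then
\begin{equation}\label{rot}
\p_tw+\nabla^\perp\Psi\cdot\nabla w=0,\qquad \Delta\Psi=w,
\end{equation}
and $P_1\Psi=0$ outside any disc about $0$ that contains $\supp\omega$. The mean angular velocity is $\zeta=r^{-2}EP_0\Psi$. Bars denote quantities computed from $\bar\omega$. Thus $\bar\zeta=\bar\Omega(0)-\bar\Omega$ is increasing, and we set $\bar h=E\bar\zeta/\bar\zeta$ and $\bar B=E\bar w/\bar\zeta\ge0$. By the two scaling symmetries of \eqref{euler}, we may assume that $\bar\zeta/r^2$, $\bar h/2$ and $\bar B/8$ are within $1/100$ of $1$ for $r\le10^3$.

\head{The reference vortex} Let $J_j$ be convolution in $\sigma$ with $e^{\delta j}J(e^{\delta j}\sigma)$. Here $J$ is Gevrey-$s_0$ and supported in $[-\frac1{10},\frac1{10}]$, with integral $1$ and vanishing moments of orders $1,\dots,n_0$. Define
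\[
\zeta^\circ=\zeta-\chi(tr^2)\zeta|_{r=0},\qquad \zeta_j=\int\vartheta'(\tau-j+1)\zeta^\circ\,d\tau,\qquad z_j=\zeta_0+J_j(\zeta_j-\zeta_0).
\]
Set $z=z_0$ for $\tau\le1$, and $z=z_{j-1}+\vartheta(\tau-j)(z_j-z_{j-1})$ for $\tau\in[j,j+1]$, $j\ge1$. On $[j,j+1]$ this depends only on the solution for $\tau\le j$. Let $w^\flat=(E+2)z$ and $\nabla\Psi^\flat=zx$, and put
\begin{gather*}
B=\frac{Ew^\flat}z,\qquad \gamma=\frac{Dz}z,\qquad f=\frac{w-w^\flat}z,\qquad U=t(\zeta-z),\\
\Phi=tr^{-2}P_{\ne}\Psi,\qquad u=(E+2)\Phi+U,\qquad v=\Theta\Phi .
\end{gather*}
As long as $\supp\omega\subset B_{2R_0}$, the functions $B,\gamma,f,U,P_1\Phi$ vanish for $r\ge3R_0$. Having defined them, we modify $z$ and $\bar\zeta$ for $r\ge4R_0$ by a fixed cutoff, so that they remain strictly increasing and equal a fixed multiple of $r^2$ for large $r$.

\head{Coordinates and vector fields} We use the coordinates $(\tau,y,\theta)$ with $y=\log z\in\R$, and put
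\[
h=Ey,\qquad T=tz,\qquad \rho=\min(z,1)+t^{-1},\qquad S=\p_\tau-\p_y,\qquad \Gamma=\p_y+T\Theta .
\]
Then $E=h\p_y$, $D=S+(1+\gamma)\p_y$ and $ST=0$. The fields $S,\Theta,\Gamma$ commute. We write $Z^\alpha=S^{\alpha_1}\Theta^{\alpha_2}$. Fix $y_0$ so that $h=2$ and $B=\gamma=f=U=P_1\Phi=0$ for $y\ge y_0$. We shall often use
\begin{equation}\label{gain}
\rho^\beta\br T^{-1/8}\lesssim t^{-1/8}.
\end{equation}
With $A_0=(E+2)^2+\Theta^2$, the second equation of \eqref{rot} gives
\begin{equation}\label{ell}
Tf=(E+2)u+\Theta v,\qquad \Theta u=(E+2)v,\qquad A_0\Phi=TP_{\ne}f .
\end{equation}
The first reads $Dw+(T+u)\Theta w-vEw=0$, which is
\begin{equation}\label{feq}
(S+\Gamma)f-Bv=N-(E+2+h)\gamma,\qquad N=-u\Theta f+v(E+h)f-\gamma(\p_y+1)f .
\end{equation}
Substituting $\p_y=\Gamma-T\Theta$ gives the null form
\begin{equation}\label{null}
N=-b_1\Theta f-b_2(\Gamma+1)f,\qquad b_1=h\Gamma\Phi+2\Phi+U-T\gamma,\qquad b_2=\gamma-hv .
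\end{equation}
By \eqref{ell}, $T(u\Theta f-v(E+h)f)=\Theta(uTf)-(E+2)(vTf)$. Inserting the formula for $Tf$ gives the Reynolds form
\begin{equation}\label{rey}
\begin{gathered}
N=-\gamma(\p_y+1)f-T^{-1}\Big[(E+3)\Theta(u^2-v^2)+\big(\Theta^2-(E+2)(E+4)\big)(uv)\Big],\\
\text{where}\quad \Theta(u^2)=T^{-1}\big(2u\Gamma u-\p_y(u^2)\big).
\end{gathered}
\end{equation}
The mean flow satisfies $tD\zeta=Q$, and so
\begin{equation}\label{mean}
DU=U+Q-T\gamma,\qquad Q=P_0(vTf)=(E+4)P_0(uv)=P_0\big(hv\,\Gamma u-h\,\Theta u\,\Gamma\Phi+4uv\big).
\end{equation}
Fix a nonzero Gevrey-$s_0$ function $V(y)\ge0$ with compact support in $y>y_0$, and put
\[
A=A_0-V\Theta P_1 .
\]
Since $VP_1\Phi=0$, we also have $A\Phi=TP_{\ne}f$.

A function of $(\tau,y)$ is \emph{admissible} if it and its derivatives of order at most $10$ satisfy bounds $|\p^\alpha_{\tau,y}(\cdot)|\le M_1^{|\alpha|+1}(|\alpha|!)^{s_0}t^{\delta|\alpha|}$ for all $\alpha$, with $M_1$ independent of $\lambda$ and $\eps$. Trigonometric polynomials in $\theta$ with such coefficients are also called admissible.

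\head{Recentering the core} Let $X(t)$ be the maximum point of $\omega$. Then $w(X)=0$, $\nabla w(X)=0$ and $\dot X=\nabla^\perp\Psi(X)$. Put
\begin{gather*}
\xi=(\xi_0,\xi_1)=\big(t^{1/2}X,\ t^{3/2}\nabla\Psi(X)\big),\qquad \cG(x)=x+\chi(tr^2)X,\\
w'=w\circ\cG,\qquad \Psi'=\Psi\circ\cG-\chi(tr^2)\nabla\Psi(X)\cdot x .
\end{gather*}
Define $f',\Phi',U',u',v',N'$ from $(w',\Psi')$ as above, with the same $z$. They equal the unprimed quantities for $T\ge2$. They stay bounded as $r\to0$, because $w'$, $\nabla w'$ and $\nabla\Psi'$ vanish at $0$. With $\mathbf e=\chi(tr^2)(tr^2)^{-1/2}x/r$, the good unknowns are
\begin{equation}\label{good}
F=P_{\ne}f'-B\,\xi_0\cdot\mathbf e,\qquad \Phi^F=\Phi'+(\xi_1-T\xi_0)\cdot\mathbf e .
\end{equation}
A \emph{core polynomial} is a polynomial without constant term whose coefficients are admissible and supported in $1\le T\le2$. The function $\gamma$ and its derivatives may always occur among its variables. We call it \emph{quadratic} if it has no linear term either.

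\begin{lemma}\label{gauge}
Suppose that $\xi_0$ is small and that $h^{\pm1}$, $B$, $(r^2/z)^{\pm1/2}$ are admissible. Then
\begin{align}
&(1+b_0')(S+\Gamma)f'+b_1'\Theta f'+b_2'\Gamma f'=\mathcal R,\label{quasi}\\
&(E+2)u'+\Theta v'=Tf'+\ell+\mathcal E,\label{ellp}\\
&(S+\Gamma)F-B\Theta\Phi^F=P_{\ne}(N'+\mathcal Q)+\xi_0\cdot\mathbf g,\qquad A\Phi^F=TF+P_{\ne}\mathcal E.\label{Feq}
\end{align}
The terms in these equations are as follows.
\begin{itemize}
\item The functions $b_0',b_1',b_2',\mathcal R$ differ from the primed versions of $0,\ b_1,\ b_2,\ Bv-b_2f-(E+2+h)\gamma$ by core polynomials. That for $b_0'$ involves only $\xi_0$, those for $b_1',b_2'$ involve $\xi,u',v'$, and that for $\mathcal R$ involves $f'$ as well.
\item The core polynomial $\ell=P_1\ell$ is linear in $\xi$.
\item $\mathcal E$ is a quadratic core polynomial in $\xi,f',u',v',\Theta u',\Theta v',\Gamma u'$. It is affine in $\Gamma u'$, with a coefficient involving only $\xi_0$.
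\item $\mathcal Q$ is a quadratic core polynomial in $\xi,u',v',f',Sf',\Theta f',\Gamma f'$.
\item $T^{1/2}\mathbf g$ is an admissible linear combination of $\p_y^l\gamma$, $l\le2$, supported in $T\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $T\le1$ the map $\cG$ is a translation, and $(w',\Psi')$ solves \eqref{rot} there. In general, let $\mathfrak E(w,\Psi)=(\p_tw+\nabla^\perp\Psi\cdot\nabla w,\ \Delta\Psi-w)$ and $Y=\chi(tr^2)X$. Multiply the two components of $\mathfrak E(w,\Psi)\circ\cG$ by $\det\nabla\cG$ and $(\det\nabla\cG)^3$. By the chain rule, they become polynomials in the derivatives of $w\circ\cG$, $\Psi\circ\cG$ and $Y$. The first is
\[
\det\nabla\cG\,\p_tw'+\big(\nabla^\perp(\Psi\circ\cG)-\operatorname{adj}(\nabla\cG)\p_tY\big)\cdot\nabla w' .
\]
On $1\le T\le2$ all powers of $t$ cancel in our normalization. This gives the form of \eqref{quasi} and \eqref{ellp}.

The differential of $\mathfrak E(w,\Psi)\circ\cG$ at $(w^\flat,\Psi^\flat,0)$ in the direction $(\dot w,\dot\Psi,Y)$ is
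\[
d\mathfrak E\big(\dot w-Y\cdot\nabla w^\flat,\ \dot\Psi-Y\cdot\nabla\Psi^\flat\big)+Y\cdot\nabla\mathfrak E(w^\flat,\Psi^\flat),\qquad \mathfrak E(w^\flat,\Psi^\flat)=(\p_tw^\flat,0).
\]
The nonzero modes of the two arguments are $zF$ and $r^2\Phi^F/t$. Moreover $Dw^\flat=z(E+2+h)\gamma$. This gives \eqref{Feq}.
\end{proof}

\subsection{Norms}

Define
\[
a_n(t)=\lambda^n(n!)^{-s}\,t^{-20-\delta n-\delta(n-n_0)_+},\qquad \Lambda=t^{2\delta}\br n^{s-1},\qquad\text{so that}\quad a_n\lesssim\br n\Lambda\,a_{n+1}.
\]
A \emph{size} is a function $m(n,\tau,y)>0$ with $|\nabla_{\tau,y}\log m|\le10$ and $m(n,\cdot)\lesssim\br{n-n'}^{10}m(n',\cdot)$. Let $I_i=(i-1,i+1)\times\mathbb T$. For a final time $\tau_*$, set
\[
\|g\|_{j,m}=\sup_\alpha\sup_{i\in\mathbb Z}\Big(\int_{-1}^{\tau_*}\frac{a_{|\alpha|}(t)^2}{m(|\alpha|,\tau,i)^2}\|Z^\alpha g(\tau)\|_{H^j(I_i)}^2\,d\tau\Big)^{1/2}.
\]
We write $g=O_j(m)$ if $\|g\|_{j,m}\lesssim1$, and $g\prec_jm$ if $g=O_j(\Lambda^Cm)$. A bound \emph{on $T\le c$} means that the integral is restricted to $te^i\le c$, and similarly for other regions. The sizes used most often are
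\[
\varpi_b=T^{-b}\ \text{ for }T\ge1,\qquad \varpi_b=T^{-3/5}\ \text{ for }T\le1 .
\]
For a size $m$ independent of $n$, we write $g=G(m)$ if
\begin{equation}\label{G}
|Z^\alpha g|\lesssim m\,(t^{2\delta}/\lambda)^n(n!)^s\br n^C,\qquad n=|\alpha|,\quad 0\le\tau\le\tau_*,\quad y\le y_0+4 .
\end{equation}
Since $\binom nj^{1-s}\le2^{-j(s-1)}$ for $j\le n/2$, these bounds multiply: $G(m)G(m')\subset G(mm')$. If $g=G(m)$ with $m$ uniformly small, a Neumann series gives $(1+g)^{-1}=G(1)$.

We collect the unknowns in two lists:
\begin{align*}
\cV_1&=(Sf',\ \Theta f',\ \Gamma f'),\\
\cV_2&=\big(f',\ u',\ \Theta u',\ \Theta v',\ \br Tv',\ \br T^{2/5}\Gamma\Phi',\ \br T^{1/4}U',\ \br T^{-3/10}\Gamma u',\ \xi\big).
\end{align*}
In the core we also use the self-similar variable $\tilde x=t^{1/2}x$ and the velocity perturbation
\[
\tV=t^{3/2}\nabla^\perp(\Psi-\Psi^\flat),\qquad \curl_{\tilde x}\tV=Tf .
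\]
Norms on $\tilde B_a=\{|\tilde x|<a\}$ always refer to $\tilde x$. Note that $T\approx|\tilde x|^2$ there.

\subsection{Bootstraps and Main Propositions}

The bootstrap hypotheses on $[0,\tau_*]$ are
\begin{align}
&\|\cV_1\|_{0,1}+\|\cV_2\|_{0,1/\Lambda}\le\eps,\label{H}\\
&|f|+|u|+T|v|+T^{2/5}|\Gamma\Phi|+T^{1/4}|U|+T^{-3/10}|\Gamma u|\le\eps t^\kappa\rho^\beta\quad\text{for }T\ge2,\label{L}\\
&\|\tV\|_{C^3(\tilde B_2)}\le\eps t^{\kappa-\beta}.\label{C}
\end{align}
They are assumed in the following three propositions.

\begin{proposition}[Section \ref{s3}]\label{pc}
Let $\Delta_*=\eps^{3/2}t^{-1/11}\rho^\beta\br T^{-5/4}$.
\begin{itemize}
\item[(a)] We have $\supp\omega\subset B_{3R_0/2}$. The functions $h^{\pm1}$, $B$, $(r^2/z)^{\pm1/2}$ are admissible, and $h-\bar h$, $B-\bar B$ are $O(\eps)$ in $W^{5,\infty}_y$. The function $\gamma$ obeys the admissible bounds multiplied by $\Delta_*$, and $|\zeta^\circ-z|\lesssim\Delta_*z$.
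\item[(b)] The functions $\tV$ and $T$ are bounded in $C^l(\tilde B_{10})$ for each $l$, and
\[
\|\tV\|_{C^{20}(\tilde B_{10})}+|\xi|\lesssim\eps^{9/10}t^{1.05\kappa-\beta},\qquad \|T\gamma\|_{C^{20}(\tilde B_{10})}\lesssim\eps t^{-1/12-\beta}.
\]
\item[(c)] $\cV_1,\cV_2=G(\eps^{9/10}t^{1.1\kappa}\rho^\beta)$.
\end{itemize}
\end{proposition}

\begin{proposition}[Sections \ref{s4} and \ref{s5}]\label{ph}
The left side of \eqref{H} is $O(\eps^{3/2})$.
\end{proposition}

\begin{proposition}[Section \ref{s6}]\label{pl}
The bounds \eqref{L} and \eqref{C} hold with $O(\eps^{1.1})$ in place of $\eps$.
\end{proposition}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
On bounded time intervals the primed variables are Gevrey-$s_0$, uniformly as $y\to-\infty$, and $\Phi=O(z^{-2})$ as $y\to+\infty$. Since $s_0<s$, the bootstrap quantities are finite and continuous in $\tau_*$. They are $O(\eps^2)$ for $\tau_*\le2$. By Propositions \ref{pc}--\ref{pl}, the bounds \eqref{H}--\eqref{C} hold for all time.

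By \eqref{Qb} below and \eqref{gain}, $\zeta$ converges uniformly to a function $\zeta_\infty$, with $t|\zeta-\zeta_\infty|\lesssim\eps t^{3\kappa}\rho^{2\beta}\br T^{-2/5}$. Put $\Omega_\infty=\Omega_c-\zeta_\infty$. For $T\ge2$ we have $|\mathbf u^r|=r|v|/t$ and $|P_{\ne}\mathbf u^\theta|=r|P_{\ne}u|/t$. Together with \eqref{C}, this gives on $B_{4R_0}$
\[
|\mathbf u^r|\lesssim\eps t^{\kappa-2}(r+t^{-1/2})^{-3/4},\qquad |\mathbf u^\theta-r\Omega_\infty|\lesssim\eps t^{\kappa-1}.
\]
Outside $B_{2R_0}$ the mean flow is constant in time, and the remaining velocity is irrotational and determined by $\mathbf u^r$ on a circle. This proves (i). The first bound in (iii) is contained in \eqref{L} and \eqref{C}.

For $T\ge2$, Proposition \ref{pc}(c) gives
\[
t(\p_t+\zeta_\infty\Theta)w=-\big[t(\zeta-\zeta_\infty)+h\Gamma\Phi+2\Phi\big]\Theta w+hv\,\Gamma w=O\big(\eps t^{5\kappa}\min(z,1)\rho^\beta T^{-2/5}\big).
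\]
For $T\le2$ the left side is $O(\eps t^{\kappa-1-\beta})$. Integration along circles gives the uniform convergence in (ii). Weak convergence follows because $P_{\ne}\mathbf u\to0$. Integrating from the time $t\approx r^{-2}$ gives $|P_{\ne}\omega_\infty|\lesssim\eps r^{9/4-10\kappa}$ for $r\le1$, which completes (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (ii), $\omega_\infty$ is equimeasurable with $\omega_{in}$, so it suffices to show that $\omega_\infty$ is not radial. Suppose it is. Its maximum is attained at $0$, since $X(t)\to0$. If $\omega_\infty(r_1)<c<\omega_\infty(r_2)$ with $r_1<r_2$, then $\{\omega(t)>c\}$ is disconnected for large $t$, which is impossible. So $\omega_\infty$ is the symmetric decreasing rearrangement of $\omega_{in}$. This is the unique minimizer of $\int|x|^2\omega$ among rearrangements. That integral is conserved, so $\omega_{in}=\omega_\infty$, a contradiction.
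\end{proof}

\section{Coordinate System and Core Estimates}\label{s3}

We prove Proposition \ref{pc} by induction on $j$. Assume (a) for $\tau\le j$, with its $O(\eps^{3/2})$ factors replaced by $\eps$. Steps 1--3 give (b), apart from the bound on $T\gamma$, and (c) for $\tau\le\min(j,\tau_*)$. Their constants do not depend on $j$. Step 4 then gives (a) for $\tau\le j+1$, and the bound on $T\gamma$. The support bound holds because particles move according to $d\sigma/d\tau=-v$, and $|v|\lesssim\eps t^{\kappa-1}$ for $r\ge1$.

\bhead{Step 1. The bulk} A \emph{leaf} is a set $\{T=\text{const},\ \tau-1\le\tau'\le\tau\}$. The fields $S$ and $\Theta$ are coordinate derivatives on it. By \eqref{H} and $\Theta u'=(E+2)v'$, we control one $y$-derivative of $f',u',v'$, with a loss of $t^C$ when $y$ is bounded above. Use Sobolev's inequality once in each of the directions $S,\Theta,\p_y$, and recall that $a_n$ decreases. For $g\in\{f',u',v',U',\Gamma\Phi',\xi\}$ and $y\le y_0+5$ we get
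\begin{equation}\label{crude}
|Z^\alpha g|\lesssim\eps\,t^{C+\delta n+\delta(n-n_0)_+}\lambda^{-n}(n!)^s\br n^C,\qquad n=|\alpha| .
\end{equation}
By \eqref{ell}, the same holds for $\Gamma u$ on $T\ge2$. It also holds after multiplication by the powers of $\br T$ in $\cV_2$.

Suppose that in addition $|g|\le m$, for a size $m\ge\eps/t$. For $n\le n_0$, interpolation on a leaf between the orders $0$ and $n_0$ gives $|Z^\alpha g|\lesssim m\,t^{(\delta+(C+1)/n_0)n}$. If $\delta n_0\ge C+1$, this and \eqref{crude} give $g=G(m)$. By \eqref{L} we obtain (c) on $T\ge2$ for every component except $\Gamma f$. For that one we use
\[
(1+b_2)\Gamma f=-Sf+Bv-b_1\Theta f-b_2f-(E+2+h)\gamma .
\]

\bhead{Step 2. Smoothness in the core} By Step 1 and \eqref{C}, $\|\tV\|_{C^1(\tilde B_{100})}\lesssim\eps t^{\kappa+2\delta-\beta}$. The function $\tilde w=tw$ solves
\begin{equation}\label{ss}
\p_\tau\tilde w+\big(\tfrac12\tilde x+\tilde u\big)\cdot\nabla_{\tilde x}\tilde w=\tilde w,\qquad \tilde u=T\tilde x^\perp+\tV,\qquad\curl\tilde u=\tilde w .
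\end{equation}
The balls $\tilde B_a$, $1\le a\le100$, are invariant under the backward flow. A backward characteristic from time $\tau$ satisfies $|\tilde x(\tau')|\lesssim e^{-(\tau-\tau')/2}+\eps e^{-\tau'/10}$. Since $|\nabla\tilde u|\lesssim|\tilde x|^2+\eps t^{-1/10}$, the integral of $|\nabla\tilde u|$ along it is bounded.

We claim that $\tilde w$ is bounded in $W^{l,p}(\tilde B_{50+50/(l+1)})$ for all $l$ and all $p<\infty$. This is known for $l=0$. Assume it for $l-1$. Interior elliptic regularity bounds $\tilde u$ in every $W^{l,p}$ on the next ball. Differentiate \eqref{ss} $l$ times. Along characteristics, $\nabla^l\tilde w$ then solves a linear equation with damping $l/2-1$ and a coefficient $O(|\nabla\tilde u|)$. The source is a sum of terms $\nabla^i\tilde u\,\nabla^{l+1-i}\tilde w$, $2\le i\le l$, and is bounded in every $L^p$.

The forward flow has Jacobian $e^{\tau-\tau'}$. For $l\ge3$ and $p>2$ we have $l/2-1>1/p$, so Duhamel's formula gives the claim. For $l=1,2$ we follow the characteristic back for a bounded time, until it lies in $\tilde B_2$ or reaches $\tau'=0$, and use \eqref{C}.

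Thus $\tilde w$, $\tilde u$, $t\zeta$ and $t\zeta^\circ$ are bounded in every $C^l(\tilde B_{40})$. The function $z$ is built from averages of dilates of $\zeta_0$ and of $\zeta^\circ(\tau')$, $\tau-3\le\tau'\le\tau$. Hence $T$, $T\gamma$ and $\tV$ are bounded in every $C^l(\tilde B_{10})$. Interpolation with a large $l$ gives the $C^{20}$ bound on $\tV$.

On $\tilde B_2$ we have $\tilde w\ge3|\tilde x|^2-O(\eps)$. Since $w(X)=0$, continuity keeps $\xi_0$ in $\tilde B_1$. There $|\nabla(tw^\flat)|\approx|\tilde x|$, so $\nabla w(X)=0$ and \eqref{C} give $|\xi_0|\lesssim\eps t^{\kappa-\beta}$. The same bound follows for $|\xi_1|=|\tilde u(\xi_0)|$.

\bhead{Step 3. The recentered core} By Step 2, the functions $t(w'-w^\flat)$ and $t^{3/2}\nabla(\Psi'-\Psi^\flat)$ are $O(\eps^{9/10}t^{1.05\kappa-\beta})$ in $C^{10}(\tilde B_2)$. At the origin they vanish to second and first order, respectively. So $f',u',v',U',\Gamma\Phi'$ have this size for $T\le2$, and the interpolation of Step 1 applies to them and to $\xi$. Finally we solve \eqref{quasi} for $\Gamma f'$ and \eqref{ellp} for $\Gamma u'$. The coefficients of these two quantities are small perturbations of $1$ and $h$. This proves (c).

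\bhead{Step 4. The reference vortex} In the core, $Q=-|\tilde x|^{-2}P_0(\tilde x\cdot\tV\,\curl\tV)$ is smooth and radial. Using this, \eqref{mean} and (c), we find
\begin{equation}\label{Qb}
|Q|\lesssim\eps^{9/5}t^{3\kappa}\rho^{2\beta}\br T^{-2/5},
\end{equation}
and $\|Q\|_{C^2(\tilde B_2)}\lesssim\eps^{9/5}t^{3\kappa-2\beta}$. Also $t\zeta|_{r=0}=\frac12\tilde w(0)=O(|\xi_0|^2)$. So $tD\zeta^\circ$ obeys the same bounds as $Q$. It is radial and vanishes at $0$, and therefore
\begin{equation}\label{Dz}
|D\zeta^\circ|\lesssim\eps^{9/5}t^{3\kappa}z\rho^{2\beta}\br T^{-7/5}.
\end{equation}

Next, time averaging converts regularity in $S$ into regularity in $\sigma$:
\begin{equation}\label{avg}
|E^{n_0}\zeta_i|\lesssim z\,e^{i(\delta n_0+C)},\qquad i\le j.
\end{equation}
If $T\le10$ throughout $[i-1,i]$, this follows from Step 2. Otherwise $T\ge2$ throughout, and $\zeta^\circ=z+U/t$. Put $c=h/(1+\gamma)$, so that $E=c(D-S)$. For $g$ compactly supported in $\tau$, integration at fixed $\sigma$ gives
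\[
E\int g\,d\tau=-\int\big(cSg+(Dc)g\big)\,d\tau .
\]
Iterating $n_0$ times and using \eqref{crude} proves \eqref{avg}.

Now let $t=e^j$ and $i=\lfloor0.99j\rfloor$. Put $\Delta_j=\eps^{3/2}t^{-1/10}\rho^\beta\br T^{-5/4}$. For $l\in\{j-1,j\}$, split
\[
\zeta_l-\zeta_0=(\zeta_l-\zeta_i)+(\zeta_i-\zeta_0).
\]
By \eqref{Dz} and \eqref{gain}, the first part is $O(\eps^{9/5}t^{3\kappa+0.02}z\rho^{2\beta}\br T^{-7/5})=O(\Delta_jz)$. The second is $O(\eps^{9/5}z)$. The operators $1-J_l$ and $J_j-J_{j-1}$ annihilate polynomials of degree less than $n_0$. By \eqref{avg}, they map the second part to $O(zt^{-\delta n_0+0.99(\delta n_0+C)})$, which is $O(zt^{-100})$ if $\delta n_0$ is large. A weighted geometric mean of these two bounds is $O(\Delta_jz)$. Derivatives may be placed on the kernels, so
\[
|E^q(z_j-z_{j-1})|\lesssim M_2^q(q!)^{s_0}t^{\delta q}\Delta_jz\quad\text{for all }q\ge0,
\]
with $M_2$ depending only on $J$. In the same way, the identity
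\[
\zeta^\circ-z_l=(\zeta^\circ-\zeta_i)-J_l(\zeta_l-\zeta_i)+(1-J_l)(\zeta_i-\zeta_0)
\]
gives $|\zeta^\circ-z|\lesssim\Delta_jz$ on $[j,\min(j+1,\tau_*)]$. This last bound is not used in Steps 1--3, so \eqref{Dz} is available on that interval when it is derived.

Summing the increments, the $(\tau,\sigma)$-derivatives of $y$ of orders $1$ through $20$ are within $O(\eps^{3/2})$ of those of $\log\bar\zeta$. They are uniformly Gevrey-$s_0$ after a local dilation of the variables by $t^\delta$. Inversion and composition in the dilated variables give (a). The bound on $T\gamma$ in (b) follows by interpolating (a) with Step 2. \qed

\section{Linear Estimates}\label{s4}

Only Proposition \ref{pc}(a) is used in this section. Unless stated otherwise, functions have no zero mode, and they vanish for $\tau<0$.

\subsection{Limiting Absorption}

In the next lemma $z=\bar\zeta(\sigma)$, and $\sigma_i=i/2+O(1)$ is the point where $y=i$. We write $H^j_k$ for the $H^j$ norm of $\psi e^{ik\theta}$.

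\begin{lemma}\label{lap}
Let $k_0\in\{1,2\}$ and $0<q<k_0$. For $|k|\ge k_0$, and for $k\operatorname{Im}c>0$ or $c=\infty$, put
\[
\mathcal L\psi=\psi''-\big(k^2+iV_k+P\big)\psi,\qquad V_k=kV\mathbf 1_{|k|=1},\qquad P=\frac{\bar Bz}{z-c}.
\]
If the local norms of $\psi$ grow no faster than $e^{q|\sigma|}$, then, uniformly in $k$, $c$ and $i$,
\[
\|\psi\|_{H^1_k(I_i)}\lesssim\sup_je^{-q|\sigma_i-\sigma_j|}\|\mathcal L\psi\|_{H^{-1}_k(I_j)} .
\]
\end{lemma}

\begin{proof}
We may take $k>0$. We prove the bound with the weighted supremum on the left as well. Write $P=\bar B\,\p_y\log(z-c)$. Modulo constants, and after translation, the functions $\log(z-c)$ on the intervals $I_j$ form a precompact family in $L^2$. Integration by parts and the bound $\|\psi\|_{L^\infty}\lesssim k^{-1/2}\|\psi\|_{H^1_k}$ show that $P:H^1_k\to H^{-1}_k$ has local norm $O(k^{-1/2})$. This settles large $k$, using the kernel of $(\p_\sigma^2-k^2)^{-1}$.

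Suppose the bound fails along a sequence with $k$ fixed. Translate to an interval where the weighted supremum is nearly attained, and normalize $\psi$ there. Along a subsequence, $\psi$ converges locally uniformly, and $\mathfrak l=\log(z-c)-\text{const}$ converges in $L^2_{loc}$. In the identity
\[
P\psi=\p_y(\mathfrak l\bar B\psi)-\mathfrak l\,\p_y(\bar B\psi),
\]
the last term is bounded in $L^1_{loc}$. So $P\psi$ converges in $H^{-1}_{loc}$, and $\psi$ converges in $H^1_{loc}$. The limit is nonzero, is $O(e^{q|\sigma|})$, and solves $\mathcal L\psi=0$ in one of three settings:
\begin{itemize}
\item the original coefficients;
\item $V=0$, $\bar B=8$ and $z=e^{2\sigma}$, if the intervals escape to $-\infty$;
\item $V=P=0$, if they escape to $+\infty$.
\end{itemize}
In the first two, $c$ is infinite or lies in the closed upper half-plane, and a real $c$ means $c+i0$. At each end $P$ converges exponentially to $0$ or $8$. Since $q<k$, the limit decays exponentially. Hence
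\[
\int|\psi'|^2+(k^2+iV_k+P)|\psi|^2\,d\sigma=0 .
\]

If $P\ge0$, the real part gives $\psi=0$. This covers the third setting, $c\le0$ and $c=\infty$.

If $\operatorname{Im}c>0$, the imaginary part gives $\psi=0$ where $\bar B>0$, and hence everywhere.

Suppose $c=z(\sigma_c)$ with $\bar B(\sigma_c)>0$. The imaginary part gives $\psi(\sigma_c)=0$. By Hardy's inequality $P\psi\in L^2_{loc}$, so $\psi\in C^1$. On $(\sigma_c,\infty)$ we have $P\ge0$, and the same identity on this half-line gives $\psi=0$ there. To the left of $\sigma_c$ we have $|\psi''(\sigma)|\lesssim\sup_{[\sigma,\sigma_c]}|\psi'|$ locally, so $\psi=0$ by Gronwall's inequality.

There remains the first setting with $c\ge\bar\zeta(R)$, where $P$ is bounded. If $k\ge2$, the real part contradicts \eqref{A2}, because $\bar Bz\,d\sigma=|\bar\omega'|\,dr$. If $k=1$, the imaginary part gives $\psi=0$ on $\supp V$, and hence everywhere.
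\end{proof}

Let $\mathcal K=z\Theta(\p_t+z\Theta)^{-1}$, where $\p_t$ is taken at fixed $y$ and the inverse is the forward one.

\begin{lemma}\label{kato}
(i) If $(\p_t+z\Theta)g=g_1+\Theta g_2$ for $t\ge1$, then on $I_i$, with time measure $dt$,
\[
\|g\|_{L^\infty L^2}+e^{i/2}\|\Theta g\|_{L^2H^{-1}}\lesssim\|g(1)\|_{L^2}+\|g_1\|_{L^1L^2}+e^{-i/2}\|g_2\|_{L^2H^1}.
\]
(ii) Let $k_0\in\{1,2\}$ and $|b-1|<k_0/2$, and let $\mathfrak a(t)\ge0$ be non-increasing. Put $[g]_j=\sup_ie^{bi}\|\mathfrak ag\|_{L^2H^j(I_i)}$. If $\phi=P_{\ge k_0}\phi$ and $[\phi]_1<\infty$, then
\[
[\phi]_1\lesssim[A\phi-\mathcal K(B\phi)]_{-1}.
\]
The same holds when $h$ and $B$ are frozen at one time.
\end{lemma}

\begin{proof}
For (i), extend the data to a slightly larger interval and take the Fourier transform in $(e^{-i}z,\theta)$. The equation becomes transport along the lines $t\mapsto(\eta-ke^it,k)$. On each line,
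\[
\int\frac{dt}{k^2+(\eta-ke^it)^2}\le\frac{\pi}{k^2e^i}.
\]
Cauchy--Schwarz bounds the supremum of $|\hat g|$ on the line, and the same integral then bounds the $L^2H^{-1}$ norm. In particular, $\mathcal K:L^2H^1(I_i)\to L^2H^{-1}(I_i)$ is bounded uniformly in $i$.

For (ii), first take the barred coefficients. After a Laplace transform in time and conjugation by $r^2$, the operator becomes $\mathcal L$. On the weighted spaces of Lemma \ref{lap}, $\mathcal L$ is invertible for $c=\infty$ by the method of continuity in $V$. It is then invertible for all $k\operatorname{Im}c>0$ by the method of continuity in $c$. The inverse is holomorphic in $c$, so it defines a causal operator.

By Plancherel's theorem, the norm of this operator from $L^2H^{-1}(I_j)$ to $L^2H^1(I_i)$ is $O(e^{j-i}e^{-q|i-j|/2})$. A causal bound on $L^2(dt)$ also holds with the weight $\mathbf 1_{t\le t_1}$. By superposition it holds with the weight $\mathfrak a^2$. Choosing $q>2|b-1|$ and summing in $j$ gives the estimate. Restoring $h$ and $B$ adds $O(\eps)[\phi]_1$ by (i), and this is absorbed.
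\end{proof}

\subsection{Elliptic Estimates in Gevrey Norms}

Let $c$ be admissible. We have $\binom nla_n/a_{n-l}\le(\lambda t^{-\delta})^l(l!)^{-s}$. By Leibniz's rule, multiplication by $c$ is bounded on every $O_j(m)$, $|j|\le3$. Moreover,
\begin{equation}\label{comm}
\text{the family }[Z^\alpha,c]g\text{, normed like }Z^\alpha g\text{, has norm }O(\lambda)\|g\|_{j,m}.
\end{equation}
Put $K=T\Theta(S+\Gamma)^{-1}=t\mathcal Kt^{-1}$. This operator commutes with $Z^\alpha$.

\begin{lemma}\label{elg}
Let $-1\le j\le2$.
\begin{itemize}
\item[(i)] If $g,Ag=O_{j-2}(m)$, then $g=O_j(m)$.
\item[(ii)] Let $k_0\in\{1,3\}$ and $|\p_y\log m+1|\le\frac{k_0}2-\frac1{10}$. Then $A^{-1}P_{\ge k_0}$ maps $O_{j-2}(m)$ to $O_j(m)$.
\item[(iii)] Let $l\ge1$, and let $m$ be non-decreasing in $y$. If $g=O_0(m)$ on $T\le c$, then $(E+l)^{-1}g$ and its $y$-derivative are $O_0(m)$ on $T\le c$. Here the inverse integrates from $y=-\infty$, and the zero mode is allowed.
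\item[(iv)] Let $m=m_0(n,t)\varpi_{7/5}$. If $Ag-K(Bg)=O_{-1}(m)$, then $g=O_1(m)$, provided each $Z^\alpha g$ has finite norm.
\end{itemize}
\end{lemma}

\begin{proof}
Each statement is first proved for a single function, with a constant independent of $\lambda$. For (i), invert $A-M_3$ with $M_3$ large. Its inverse gains two derivatives and has rapid off-diagonal decay. For (ii), use the kernel $-e^{-|k||\sigma-\sigma'|}/2|k|$ of $r^2A^{-1}r^{-2}$ when $|k|\ge2$. When $|k|=1$, use Lemma \ref{lap} with $c=\infty$, treating $h-\bar h$ as a perturbation, together with
\[
A^{-1}=(A-M_3)^{-1}-M_3A^{-1}(A-M_3)^{-1}.
\]
Part (iii) follows from the kernel $e^{-l(\sigma-\sigma')}\mathbf 1_{\sigma'<\sigma}$. For (iv), note that $1/\varpi_{7/5}=\max(T^{3/5},T^{7/5})$. Apply Lemma \ref{kato}(ii) to $g/t$, with $b=\frac35$ and $b=\frac75$ and the non-increasing weights $\mathfrak a=t^{b+1/2}a_nm_0^{-1}\mathbf 1_{\tau\le\tau_*}$.

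Now apply these bounds to $Z^\alpha$ of the unknown. The commutators involve only derivatives of lower order. By \eqref{comm} they are absorbed for small $\lambda$, first in the supremum over $|\alpha|\le n$ and then as $n\to\infty$.
\end{proof}

\subsection{Free Transport and the Linearized System}

\begin{lemma}\label{tr}
Let $(S+\Gamma)g=g_1$, with both functions supported in $y\le y_0$. Let $1\le j\le3$.
\begin{itemize}
\item[(i)] If $g_1=O_0(m)$, then $g=O_0(m/\br n)$. This also holds for the zero mode, and on $T\le c$.
\item[(ii)] If $g_1\prec_{-j}m$ and $g\prec_{1-j}m$, then $T\Theta g\prec_{-j}m$ and $g\prec_{-j}m/\br T$.
\item[(iii)] If $g_1\prec_{-j}m$ and $g\prec_{1-j}\br Tm/\br n$, then $g\prec_{-j}m/\br n$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $S+\Gamma=\p_\tau+T\Theta$ commutes with $Z^\alpha$,
\[
Z^\alpha g(\tau,y,\theta)=\int_0^\tau(Z^\alpha g_1)\big(\tau',y,\theta-(e^\tau-e^{\tau'})e^y\big)\,d\tau' .
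\]
The shear in this formula has norm $O((1+T(\tau-\tau'))^j)$ on $H^{-j}(I_i)$. The weight $a_n/m$ decreases at least at the rate $\delta\br n$. Young's inequality therefore gives
\begin{equation}\label{damp}
g_1=O_{-j}(m)\quad\Longrightarrow\quad g=O_{-j}\big((1+T/\br n)^jm/\br n\big),\qquad 0\le j\le3 .
\end{equation}
This proves (i).

For (ii), let $M_4$ be large. For the modes and times with $|k|te^i\le M_4\br n\Lambda$, \eqref{damp} bounds $T\Theta g$ with size $\Lambda^{j+1}m$. For the others, use
\begin{equation}\label{id}
T\Theta Z^\alpha g=Z^\alpha g_1-\p_yZ^\alpha g-SZ^\alpha g .
\end{equation}
The first two terms are controlled by hypothesis. Since $a_n\lesssim\br n\Lambda a_{n+1}\le M_4^{-1}|k|te^ia_{n+1}$, the last is $O(M_4^{-1})$ times the norm of $T\Theta g$ being estimated. That norm is finite, because $g\prec_{1-j}m$ and $T$ is bounded on the support for $\tau\le\tau_*$. So this term is absorbed.

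For (iii), use \eqref{damp} when $te^i\le M_4\br n\Lambda$. Otherwise multiply \eqref{id} by $\br n/T$, and absorb the last term in the same way.
\end{proof}

\begin{proposition}\label{lin}
Let $(S+\Gamma)g-B\Theta\phi=\mathcal N$ and $\phi=A^{-1}(Tg)$. Assume that $g$ and $\mathcal N$ are supported in $y\le y_0$, and that each $Z^\alpha g$ has finite norm in $O_0(\varpi_0)$. Let $e_1=\eps^{3/2}t^{-1/10}$, and suppose $\mathcal N\prec_0e_1\varpi_0$ and $\mathcal N\prec_{-2}e_1\varpi_{7/5}$. Then
\begin{gather}
\Theta\phi\prec_0e_1\varpi_1,\qquad \Theta\phi\prec_1e_1\varpi_0,\qquad \Gamma\phi\prec_0e_1\varpi_{2/5},\qquad \Gamma\phi\prec_1e_1\varpi_{-3/10},\label{l1}\\
g\prec_0e_1\varpi_0/\br n,\qquad \phi\prec_2t^3e_1\varpi_{7/5}/\br n.\label{l2}
\end{gather}
\end{proposition}

\begin{proof}
We omit the factor $e_1$ from all sizes. The function $p=\Theta\phi$ solves $Ap=K(\mathcal N+Bp)$. Put $p^0=A^{-1}K\mathcal N$ and $p^1=A^{-1}K(Bp^0)$.

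Apply Lemma \ref{tr}(i), and then (ii) with $j=1,2,3$. We get successively $K\mathcal N\prec_{-1}\varpi_0$, $K\mathcal N\prec_{-2}\varpi_1$ and $K\mathcal N\prec_{-3}\varpi_{7/5}$. By Lemma \ref{elg}(ii),
\[
p^0\prec_0\varpi_1,\qquad p^0\prec_{-1}\varpi_{7/5}.
\]
The same argument gives $K(Bp^0)\prec_{-1}\varpi_1$ and $K(Bp^0)\prec_{-2}\varpi_{7/5}$, so $p^1\prec_0\varpi_{7/5}$. Applying it once more gives $K(Bp^1)\prec_{-1}\varpi_{7/5}$. The remainder $p^R=p-p^0-p^1$ solves
\[
Ap^R-K(Bp^R)=K(Bp^1),
\]
so $p^R\prec_1\varpi_{7/5}$ by Lemma \ref{elg}(iv). Altogether,
\begin{equation}\label{pb}
\Theta\phi\prec_0\varpi_1,\qquad \Theta\phi\prec_{-1}\varpi_{7/5}.
\end{equation}

Thus $\mathcal N+B\Theta\phi$ obeys the same bounds as $\mathcal N$. By interpolation it is also $\prec_{-1}\varpi_{7/10}$. Lemma \ref{tr} now gives
\[
g\prec_0\varpi_0/\br n,\qquad T\Theta g\prec_{-1}\varpi_0,\qquad g\prec_{-1}\varpi_{7/10}/\br n,\qquad g\prec_{-2}\varpi_{7/5}/\br n .
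\]
By Lemma \ref{elg}(i), $\Theta\phi\prec_1\varpi_0$ and $\phi\prec_2\varpi_{-1}$. Since $T\lesssim t$ on $\supp g$, Lemma \ref{elg}(ii) completes \eqref{l2}.

One derivative $S$ costs a factor $\br n\Lambda$. So $\Gamma g=\mathcal N+B\Theta\phi-Sg$ satisfies $\Gamma g\prec_0\varpi_0$ and $\Gamma g\prec_{-2}\varpi_{7/5}$. Finally,
\begin{equation}\label{AG}
A\Gamma\phi=T\Gamma g+\big(A+[A,\p_y]\big)\phi+[A,T]\Theta\phi,
\end{equation}
where $T^{-1}[A,T]$ is a first-order operator with admissible coefficients. By \eqref{pb} and Lemma \ref{elg}(i), $\Gamma\phi\prec_0\varpi_{2/5}$ and $\Gamma\phi\prec_2\varpi_{-1}$. Interpolation gives the last bound in \eqref{l1}.
\end{proof}

\section{Nonlinear Gevrey Estimates}\label{s5}

In this section we prove Proposition \ref{ph}.

\subsection{Product Bounds}

\begin{lemma}\label{prod}
Suppose that $b=G(m_b)$, $b=O_0(m_b')$, $c=G(m_c)$ and $c=O_0(m_c')$. On $\tau\ge0$, $y\le y_0+2$, we have
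\[
bc=O_0(m_bm_c'+m_cm_b').
\]
For $|\alpha|=n+1$, the functions $a_n[Z^\alpha,b]c$ obey the corresponding $L^2$ bounds with size $\br n(t^{2\delta}m_bm_c'+\Lambda m_cm_b')$.
\end{lemma}

\begin{proof}
Let $n>2n_0$. In each Leibniz term, place the factor with $l\le n/2$ derivatives in $L^\infty$. Since $n-l\ge n_0$,
\[
\binom nl\frac{a_n}{a_{n-l}}(t^{2\delta}/\lambda)^l(l!)^s=\binom nl^{1-s}\le2^{-l(s-1)},
\]
which is summable against any power of $\br l$.

In the commutator, consider first the terms with $1\le l\le(n+1)/2$ derivatives on $b$. They carry the factor
\[
\binom{n+1}l\frac{a_n}{a_{n+1-l}}(t^{2\delta}/\lambda)^l(l!)^s\lesssim\br nt^{2\delta}l^s\binom n{l-1}^{1-s}.
\]
For the other terms, use $a_n\lesssim\br n\Lambda a_{n+1}$ and the first computation.

For $n\le2n_0$, use on each leaf the Moser inequalities
\[
\|bc\|_{H^n}\lesssim\|b\|_{L^\infty}\|c\|_{H^n}+\|c\|_{L^\infty}\|b\|_{H^n},\qquad
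\|[Z^\alpha,b]c\|_{L^2}\lesssim\|b\|_{W^{1,\infty}}\|c\|_{H^n}+\|c\|_{L^\infty}\|b\|_{H^{n+1}} .
\]
The weights are comparable along a leaf, and $a_n\lesssim a_l$ for $l\le n$. We integrate over the leaves. On the part of a leaf with $\tau<0$ we use the initial bounds.
\end{proof}

Because of the factor $t^{-20}$ in $a_n$, the function $\gamma$ and its first few derivatives are $O_0(\eps^{3/2}t^{-9}/\br n)$. Lemma \ref{prod}, \eqref{H} and Proposition \ref{pc} now bound every product in Lemma \ref{gauge}.

The null form \eqref{null} gives $N'=O_0(\eps^{19/10}t^{2\kappa}\rho^\beta\br T^{-1/4})$. On $T\ge2$, the Reynolds form \eqref{rey} gives $N=O_{-2}(\eps^{19/10}t^{2\kappa}\rho^\beta T^{-17/10})$. Here the worst term is $T^{-2}u\Gamma u$, and for the $\gamma$ term we use $f=O_{-1}(\eps/T)$, which follows from \eqref{ell}. With $e_1=\eps^{3/2}t^{-1/10}$, \eqref{gain} yields
\begin{equation}\label{force}
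N',\mathcal Q=O_0(e_1),\qquad N'=O_{-2}(e_1\br T^{-7/5}),\qquad \xi_0\cdot\mathbf g=O_0(e_1\varpi_{7/5}),\qquad \mathcal E=O_0(e_1/\Lambda).
\end{equation}
The last bound holds because $\mathcal E$ involves only $\cV_2$.

\subsection{The Estimate of $\cV_2$}

Multiply all unknowns by $\vartheta(\tau)$, so that Section \ref{s4} applies. This adds $O(\eps^2)$ forcing supported in $0\le\tau\le1$, and we suppress the cutoff in the notation. Put
\[
e_2=\eps^{3/2}t^{-1/20}/\Lambda,\qquad e_3=\eps^{3/2}/\Lambda .
\]
We must show that $\cV_2=O_0(e_3)$. If $s-1$ and $\delta$ are small enough, then
\begin{equation}\label{trade}
\Lambda^C\min\big(1,t^3/\br n\big)e_1\le\Lambda^C\big(t^3/\br n\big)^{(C+1)(s-1)}e_1\le e_2 .
\end{equation}
This is the condition that fixes $s$.

\bhead{The good unknowns} Write $\Phi^F=\phi+A^{-1}P_{\ne}\mathcal E$, with $\phi=A^{-1}(TF)$. The second part is $O_2(e_1\varpi_{7/5}/\Lambda)$. Move its contribution in \eqref{Feq} to the right side. By \eqref{force}, Proposition \ref{lin} applies to $(F,\phi)$. Combining \eqref{l1} and \eqref{l2} by means of \eqref{trade}, we obtain
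\begin{equation}\label{outer}
\begin{gathered}
F=O_0(e_2\varpi_0),\qquad \Theta\Phi^F=O_0(e_2\varpi_1),\qquad \Theta\Phi^F=O_1(e_2\varpi_0),\\
\Gamma\Phi^F=O_0(e_2\varpi_{2/5}),\qquad \Gamma\Phi^F=O_1(e_2\varpi_{-3/10}).
\end{gathered}
\end{equation}
Note that $\Gamma(E+2)\Phi=(E+2)\Gamma\Phi+(\p_yh)\p_y\Phi-hTv$. Once $\xi$ is bounded, \eqref{good} and \eqref{outer} therefore control the nonzero modes of $\cV_2$ on $T\ge c$, for any fixed $c>0$.

\bhead{The first mode and the center} For $T\le1$, the bounded function $P_1\Phi'$ solves $(E+1)(E+3)P_1\Phi'=TP_1f'$. So it is obtained by integrating twice from $y=-\infty$. Let $Y_c$ be the norm of $P_1f'$ in $O_0(e_2)$ on $T\le c$. By Lemma \ref{elg}(iii), the norm of $P_1\Phi'$ in $O_2(e_2)$ on $T\le c$ is $O(cY_c)$. By \eqref{feq} and Lemma \ref{tr}(i), $Y_c\lesssim1+cY_c$. For a small fixed $c$ we conclude that $P_1f'=O_0(e_2)$ and $P_1\Phi'=O_2(e_2)$ on $T\le c$.

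Now read \eqref{good} as an equation for $\xi_0$ and $\xi_1$ on the boxes with $c/e\le te^i\le c$. There $B\ge7$ and $|\mathbf e|\approx1$. On these boxes $t^{-1/20}\lesssim e^{i/20}$, which is summable over $i\le0$. Hence $\xi=O_0(e_3)$.

\bhead{The other modes in the core} For $|k|\ge2$, the primed and good unknowns coincide. Lemma \ref{elg}(ii) with $k_0=3$, applied to $\chi(T)P_{\ge3}\Phi'$, shows that this function is $O_2(e_2)$.

For $|k|=2$ and $T\le1$ we have $E\Phi'_k=(E+4)^{-1}(Tf'_k)=O_1(e_2T^{2/5})$. Since $t^{-1/20}T^{2/5}\lesssim z^{1/20}$ in the core, we get $\p_y(\chi(T)\Phi_k')=O_1(e_3z^{1/20})$. Integration in $y$ gives $\chi(T)\Phi'_k=O_2(e_3)$. Then \eqref{feq} and Lemma \ref{tr}(i) give $P_{\ge2}f'=O_0(e_3)$ on $T\le c$.

\bhead{The zero mode} The terms linear in $\xi$ have no zero mode. Thus
\[
(S+\Gamma)P_0f'=P_0(N'+\mathcal Q)-(E+2+h)\gamma,
\]
and $P_0f'=O_0(e_1/\br n)$. By \eqref{ellp} and Lemma \ref{elg}(iii), $U'=O_1(e_1/\br n+e_1/\Lambda)$ on $T\le100$.

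For $T\ge2$, write \eqref{mean} as $(\p_\tau-1)U=Q-T\gamma-\gamma\p_yU$. By Lemma \ref{prod}, $Q=O_0(\eps^{19/10}t^{2\kappa}\rho^\beta T^{-2/5})$. So the right side is $O_0(e_1T^{-1/4})$, by \eqref{gain}. Apply Lemma \ref{tr}(i) to $(1-\chi(T/2))U/t$. We get $U\prec_0e_1T^{-1/4}/\br n$ on $T\ge20$. On this region it follows that
\[
\p_yU=\p_\tau U-SU\prec_0e_1,\qquad \p_yU=h^{-1}(TP_0f-2U)\prec_0te_1/\br n .
\]
By \eqref{trade}, the zero modes of $\cV_2$ are $O_0(e_2)$. This completes the proof that $\cV_2=O_0(e_3)$.

\subsection{The Estimate of $\cV_1$}

Let $|\alpha|=n+1$, $g=a_nZ^\alpha f'$ and $p_n=-\p_\tau\log a_n\ge20+\delta n$. By \eqref{quasi},
\begin{multline*}
\big((1+b_0')(S+\Gamma+p_n)+b_1'\Theta+b_2'\Gamma\big)g\\
=a_n\big(Z^\alpha\mathcal R-[Z^\alpha,b_0'](S+\Gamma)f'-[Z^\alpha,b_1']\Theta f'-[Z^\alpha,b_2']\Gamma f'\big).
\end{multline*}
The bound on $\cV_2$ gives $\mathcal R=O_0(e_3)$. Each $b_l'$ is $G(\eps^{9/10}t^{1.1\kappa}\rho^\beta\br T^{-1/4})$ and $O_0(e_3\br T^{-1/4})$. By Lemma \ref{prod} and \eqref{gain}, the right side is $O(\br n\eps^{3/2})$ in $L^2((0,\tau_*)\times I_i)$, uniformly in $i$.

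The divergence of the vector field on the left is $(S+\Gamma)b_0'+\Theta b_1'+\Gamma b_2'$. It is uniformly small by Proposition \ref{pc}, since $\Gamma v'=\Theta\Gamma\Phi'$. Multiply the equation by $e^{-|y-i|}g$ and integrate over $0\le\tau\le\tau_*$. For the weighted space-time $L^2$ norm we obtain
\[
p_n\|g\|^2\lesssim\eps^4+\br n\eps^{3/2}\|g\| .
\]
Hence $Sf',\Theta f'=O_0(\eps^{3/2})$. Equation \eqref{quasi} and Lemma \ref{prod} then give $\Gamma f'=O_0(\eps^{3/2})$. This proves Proposition \ref{ph}. \qed

\section{Depletion and Decay Estimates}\label{s6}

In this section we prove Proposition \ref{pl}. We work with the unprimed variables and put $\varphi=\Phi/t$. At fixed $\sigma$,
\begin{equation}\label{low}
(\p_t+z\Theta)P_{\ne}w-(Ew^\flat)\Theta\varphi=P_{\ne}\mathfrak n,\qquad t^2\mathfrak n=-\tV\cdot\nabla_{\tilde x}\curl\tV .
\end{equation}
Equivalently, $t\mathfrak n/z=N+\gamma(\p_y+1)f$. By \eqref{null}, \eqref{gain} and Proposition \ref{pc},
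\begin{equation}\label{nb}
|t\mathfrak n/z|\lesssim\eps^{9/5}t^{-1/10}\rho^\beta\ \text{ for }T\ge2,\qquad \|t^2\mathfrak n\|_{C^{10}(\tilde B_{10})}\lesssim\eps^{9/5}t^{-1/10-\beta}.
\end{equation}

We need one elliptic fact. At a fixed time, $k^2+B\ge0.9$ everywhere, and $k^2+B\ge8$ for $r\le1$. Consider the two positive solutions of $\psi''=(k^2+B)\psi$ that decay at one end. Comparison in the Riccati equation shows that their logarithmic derivatives have modulus at least $0.9$ everywhere, and at least $5/2$ for small $r$. Hence the Green's function of $A_0-B$ on the mode $k\ne0$ satisfies
\begin{equation}\label{green}
|\mathsf G_k(\sigma,\sigma')|\lesssim e^{2(\sigma'-\sigma)}\exp\Big(-\Big|\int_\sigma^{\sigma'}\big(\tfrac52\mathbf 1_{(-\infty,0)}+\tfrac9{10}\mathbf 1_{(0,\infty)}\big)\Big|\Big),
\end{equation}
uniformly in $k$. Consequently, for $-\frac94<p<\frac14$, the operator $(A_0-B)^{-1}$ maps sources of size $z^p$ supported in $y\le y_0$ to functions of size $z^p$ for $z\le1$ and $z^{-7/5}$ for $z\ge1$. Depletion comes from the fact that $p=\beta>0$ is allowed.

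\subsection{The Modes $|k|\ge2$}

A star denotes coefficients frozen at $\tau_*$. The function $g=P_{\ge2}w/z_*$ satisfies
\begin{gather*}
\p_tg+\Theta Lg=\mathfrak n_*,\qquad Lg=z_*g-B_*A_0^{-1}(z_*g),\\
z_*\mathfrak n_*=P_{\ge2}\big(\mathfrak n-(z-z_*)\Theta w+E(w^\flat-w^\flat_*)\Theta\varphi\big).
\end{gather*}
Consider functions $\mathfrak f=P_{\ge2}\mathfrak f$ supported in $y\le y_0$, with a limit $\mathfrak f_0(\theta)$ at $r=0$ that contains only the modes $\pm2$. For these, put
\[
|\mathfrak f|_*=\|\mathfrak f_0\|_{L^2_\theta}+\sup_rz_*^{-\beta}\|\mathfrak f-\mathfrak f_0\|_{L^2_\theta}.
\]
We claim that
\begin{equation}\label{ns}
|g(1)|_*\lesssim\eps^2,\qquad |\mathfrak n_*|_*\lesssim\eps^{3/2}t^{-21/20}.
\end{equation}
By Proposition \ref{pc}(a) and (b), the function $Dz/r^2$ has a limit $O(\eps t^{-1/12})$ at $r=0$. It differs from this limit by $O(\eps t^{-1/12}z^\beta)$, together with two $E$-derivatives. Integrating in $\tau$, the same holds for $(z-z_*)/r^2$. In particular $z_*/r^2=\text{const}+O(z^\beta)$ and $B_*=8+O(z^\beta)$. Integration also gives $|E^l(z-z_*)|\lesssim\Delta_*z$ for $l\le2$.

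For $T\ge2$, the last bound and \eqref{nb} suffice for \eqref{ns}. For $T\le2$ we use the Taylor expansions of the smooth functions $t^2\mathfrak n$, $tP_{\ne}w$ and $t^2P_{\ne}\Psi$. Their modes $|k|\ge3$ are $O(|\tilde x|^3)$. Their modes $\pm2$ are multiples of $|\tilde x|^2$ up to $O(|\tilde x|^4)$. Since $t^{-\beta}T^{1/2}\lesssim z^\beta$ there, \eqref{ns} follows.

Next we invert $L$. Given $\mathfrak f$, put
\[
p=(A_0-B_*)^{-1}\mathfrak f,\qquad L^{-1}\mathfrak f=\frac{A_0p}{z_*}=\frac{\mathfrak f+B_*p}{z_*}.
\]
Then $LL^{-1}\mathfrak f=\mathfrak f$, and $L^{-1}Lg=g$. The operator $A_0$ annihilates $e^{\pm2i\theta}$. So $p+\chi(r^2)\mathfrak f_0/8$ has a source of size $z^\beta|\mathfrak f|_*$, and by \eqref{green} it has that size too. In $\mathfrak f+B_*p$ the limits at $r=0$ cancel. Therefore
\[
\|L^{-1}\mathfrak f\|_{L^2_\theta}\lesssim z^{\beta-1}|\mathfrak f|_* .
\]

Let $W=L^{-1}g$, and now let $p=A_0^{-1}(z_*W)$. Then
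\[
(\p_t+z_*\Theta)W=B_*\Theta p+L^{-1}\mathfrak n_*,\qquad g=z_*W-B_*p .
\]
Let $W^0$ solve the first equation without the term $B_*\Theta p$, with the same initial value. Then $A_0p-\mathcal K(B_*p)=z_*W^0$. By \eqref{ns} and Lemma \ref{kato}(i), the right side is $O(\eps^{3/2}z^{\beta-1/2})$ in the local $L^2H^{-1}$ norms. Lemma \ref{kato}(ii), with $k_0=2$ and $b=3/8$, gives the same bound for $p$ in the local $L^2H^1$ norms. Part (i) of that lemma then gives $W=O(\eps^{3/2}z^{\beta-1})$ in the local $L^\infty L^2$ norms. Thus, on unit boxes in $(\tau,y)$,
\begin{equation}\label{box}
\|P_{\ge2}f\|_{L^2(d\tau\,dy\,d\theta)}\lesssim\eps^{3/2}z^\beta(1+T^{-1/2}).
\end{equation}

\subsection{The Modes $k=\pm1$}

Here we keep the time-dependent $z$. Put $\mu=(E+1)\varphi_k$, so that $w_k=(E+3)\mu$. Both $\mu$ and $\varphi_k$ vanish for $r\ge2R_0$. Since $Ew^\flat=E(E+2)z$,
\[
zw_k-(Ew^\flat)\varphi_k=(E+3)\big(z\mu-(Ez)\varphi_k\big).
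\]
Integrating \eqref{low} from $r=0$ gives
\begin{equation}\label{mu}
\p_t\mu+ik\big(z\mu-(Ez)\varphi_k\big)=\mathfrak m:=(E+3)^{-1}\mathfrak n_k .
\end{equation}
Divide by $Ez$ and apply $E+1$. The function $q=(E+1)(\mu/Ez)$ then satisfies
\begin{equation}\label{q}
(\p_t+ikz)q=(E+1)\Big(\frac{\mathfrak m}{Ez}+\mu\,\p_t\frac1{Ez}\Big)=O\big(\eps^{3/2}t^{-21/20}z^\beta\big).
\end{equation}
For $T\ge2$, this bound follows from \eqref{nb} and the bounds on $w_k$ and $\gamma$. For $T\le2$, the expression in parentheses is $|\tilde x|^{-1}$ times a smooth radial function. By \eqref{nb} and Proposition \ref{pc}(b), that function is $O(\eps^{3/2}t^{-21/20-\beta})$ in $C^2$. Since $E+1$ annihilates $1/r$, what remains carries a factor $T^{1/2}$, as required.

It follows that $|q|\lesssim\eps^{3/2}z^\beta$. To recover $\mu$ we use
\[
\frac\mu{Ez}=-\frac1r\int_r^\infty q\,dr',
\]
and here we need cancellation. Fix $t\ge e$. For $t'\in[t/e,t]$, let $I(t')=\int_{t^{-1/2}}^\infty q(t')\,dr$. Divide \eqref{q} by $ikz$ and integrate by parts in time. On every subinterval of $[t/e,t]$ we get
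\[
\Big|\int I\,dt'\Big|\lesssim\eps^{3/2}\int_{t^{-1/2}}^{2R_0}r^{2\beta-2}\,dr\lesssim\eps^{3/2}t^{1/2-\beta}.
\]
On the other hand, $I=-r\mu/Ez$ at $r=t^{-1/2}$. So \eqref{mu} and Proposition \ref{pc}(b) give $|I'|\lesssim\eps^{9/10}t^{1.1\kappa-3/2-\beta}$. Interpolation yields $|I(t)|\lesssim\eps^{6/5}t^{0.55\kappa-1/2-\beta}$. Since $w_k=(Ez)q+O(|\mu|)$, we conclude that
\begin{equation}\label{one}
|P_1f|\lesssim\eps^{6/5}t^{0.55\kappa}\rho^\beta(1+T^{-1/2}).
\end{equation}

\subsection{Pointwise Bounds and the Stream Function}

On a unit cube in $\R^3$ we have
\[
\|g\|_{L^\infty}\lesssim\|g\|_{L^2}^{2/5}\|\nabla g\|_{L^\infty}^{3/5}+\|g\|_{L^2}.
\]
For $T\ge2$, apply this to $P_{\ge2}f$ in the coordinates $(\tau,\log T,\theta-T)$, whose coordinate fields are $S,\Gamma,\Theta$. In the core, apply it to $TP_{\ge2}f$ in the coordinates $(\tau,\tilde x)$. The $L^2$ norm is bounded by \eqref{box}, and the gradient by Proposition \ref{pc} and \eqref{ss}. Together with \eqref{one}, this gives the bound $O(\eps^{1.14}t^{0.66\kappa}\rho^\beta)$ for $P_{\ne}f$ on $T\ge2$ and for $TP_{\ne}f$ on $\tilde B_6$.

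Put $e_4=\eps^{1.1}t^{0.7\kappa}\rho^\beta$. Interpolating with the high derivatives in Proposition \ref{pc}(b) and (c), we obtain
\[
\|TP_{\ne}f\|_{C^5(\tilde B_5)}\lesssim\eps^{1.12}t^{0.68\kappa-\beta},\qquad |Z^\alpha P_{\ne}f|\lesssim e_4\ \text{ for }T\ge2 .
\]
Here and below, $|\alpha|$ is bounded by an absolute constant. One more interpolation gives $|Z^\alpha\Gamma P_{\ne}f|\lesssim e_4$ for $2\le T\le16$. On this annulus $B\ge7$, so \eqref{feq} gives $|Z^\alpha v|\lesssim t^{C\delta}e_4$. By \eqref{ell}, the same holds for $\p_yZ^\alpha v$. The maximum principle and interior elliptic regularity now bound $t^2P_{\ne}\Psi$ in $C^4(\tilde B_3)$ by $O(\eps^{1.1}t^{0.8\kappa-\beta})$. This improves the non-radial parts of \eqref{C}, and of \eqref{L} for $T\le8$.

For larger $T$, let $\chi_1=1-\chi(T/2)$. Since $T\Theta f=A_0v$, \eqref{feq} gives
\begin{equation}\label{AB}
(A_0-B)(\chi_1v)=\chi_1P_{\ne}\big(N-Sf-\p_yf\big)+[A_0,\chi_1]v .
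\end{equation}
Say that $g\in\mathsf W^j_b$ if, for the $\alpha$ in use, the local $W^{j,\infty}_y$ norms of $Z^\alpha P_{\ne}g$ on $T\ge2$ are $O(t^{C\delta}e_4T^{-b})$. The operator $(A_0-B)^{-1}$ maps sources in $\mathsf W^{j-2}_b$, supported in $\{T\ge2,\ y\le y_0\}$, to $\mathsf W^j_b$, for $|j|\le1$ and $0\le b\le7/5$. This follows, mode by mode, from \eqref{green} and local regularity for ordinary differential equations. It costs a fixed number of $\Theta$-derivatives. Commutators with $S$ are sources of the same kind with fewer derivatives $S$, and are handled by induction.

By \eqref{null}, \eqref{rey} and Proposition \ref{pc}, $N\in\mathsf W^0_0\cap\mathsf W^{-2}_{7/5}$. We also know that $f\in\mathsf W^0_0$. Using \eqref{AB} and $P_{\ne}f=T^{-1}A_0\Phi$ alternately, we obtain in turn
\[
v\in\mathsf W^1_0,\qquad f\in\mathsf W^{-1}_1,\qquad v\in\mathsf W^0_1,\qquad f\in\mathsf W^{-2}_2,\qquad v\in\mathsf W^{-1}_{7/5}.
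\]
By \eqref{feq}, $\Gamma f\in\mathsf W^0_0\cap\mathsf W^{-2}_{7/5}$. Local regularity in \eqref{AG} then gives $\Gamma\Phi\in\mathsf W^0_{2/5}\cap\mathsf W^2_{-1}$, and hence $\Gamma\Phi\in\mathsf W^1_{-3/10}$. Since $\delta\ll\kappa$, these bounds improve the nonzero modes in \eqref{L}.

\subsection{The Mean Flow}

By Proposition \ref{pc}(a), $|U|\lesssim T\Delta_*$ for $T\ge2$. Interpolation on leaves with Proposition \ref{pc}(c) gives $|SU|\lesssim\eps^{6/5}\rho^\beta T^{-1/4}$. From
\[
(1+\gamma)\p_yU=-SU+U+Q-T\gamma
\]
and \eqref{Qb}, the same bound holds for $\p_yU$. It therefore holds for $TP_0f=(E+2)U$.

In the core, the radially symmetric part of $\tV$ is $U\tilde x^\perp$. On $\tilde B_3$ we have
\[
|U|\lesssim T\Delta_*+|\xi_0|^2\lesssim\eps^{3/2}t^{-1/11-\beta}.
\]
Interpolation with Proposition \ref{pc}(b) gives $\|U\tilde x^\perp\|_{C^3(\tilde B_2)}\lesssim\eps^{6/5}t^{-\beta}$. This completes the proof of Proposition \ref{pl}, and with it that of Theorem \ref{main}. \qed

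\end{document}
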